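\documentclass{amsart}

\usepackage{lmodern}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\unit}{\mathbf{1}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mo}[1]{\operatorname{#1}}
\newcommand{\ideal}[1]{\langle #1\rangle}
\newcommand{\Zp}{\bb{Z}_{(p)}}
\newcommand{\CPoi}{\mc{C}[\mathrm{Poi}]}
\newcommand{\FI}{\mathrm{FI}}

\title{Short Proofs for the Exact-Nilpotence Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hyslop showed that the exact-nilpotence condition, the local form of the nerves of steel conjecture, fails in the free non-rigid category on a pointed object, and holds for perfect modules over a connective rational $\bb{E}_\infty$-ring with local $\pi_0$. We give short, direct proofs of both theorems. The first is a Krull intersection argument. For the second, we write down the required object as the image of a Young symmetrizer, and rationality is not needed. A further computation with the same symmetrizers gives the nerves of steel conjecture for perfect modules over an arbitrary $\bb{E}_\infty$-ring.
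\end{abstract}

\subjclass[2020]{18G80; 55P43}
\keywords{Tensor triangular geometry, nerves of steel, Young symmetrizer, $\bb{E}_\infty$-ring.}

\maketitle

\section{Introduction}

Balmer's homological spectrum \cite{Bal20a} records what is needed to detect $\otimes$-nilpotent maps in a tensor triangulated category. For a rigid category it surjects onto the Balmer spectrum, and the assertion that this surjection is a bijection became known as the nerves of steel conjecture. Barthel, Hyslop and Ramzi \cite{BHR26} disproved the conjecture, and Coulembier \cite{Cou26} gave a second counterexample. The remaining question is which categories satisfy it. This can be asked without mentioning either spectrum.

\begin{definition}
A \textit{2-ring} is an essentially small, idempotent complete, stably symmetric monoidal $\infty$-category. A \textit{tt-category} is a rigid 2-ring. A nonzero 2-ring is \textit{local} if $u\otimes v\simeq 0$ forces $u$ or $v$ to be $\otimes$-nilpotent.
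\end{definition}

\begin{definition}\label{def:enc}
A local 2-ring satisfies the \textit{exact-nilpotence condition} if for each fiber sequence
\begin{equation}\label{eq:seq}
y\xrightarrow{g}\unit\xrightarrow{f}x
\end{equation}
there are $z\not\simeq 0$ and $n\geq 1$ with $z\otimes g^{\otimes n}=0$ or $z\otimes f^{\otimes n}=0$.\footnote{The wording in \cite{Hys24} is that $z\otimes g$ or $z\otimes f$ is $\otimes$-nilpotent. Replacing $z$ by a tensor power shows that the two versions agree when no nonzero object is $\otimes$-nilpotent, as in any tt-category. If some nonzero object is $\otimes$-nilpotent, that wording is satisfied trivially, and Definition~\ref{def:enc} is the meaningful version.}
\end{definition}

A tt-category satisfies the nerves of steel conjecture exactly when its localizations at all primes satisfy this condition; see \cite[Theorem A.1]{Bal20b}, \cite[Theorem 1.6]{Hys24} and \cite[\S 1]{BHR26}. Hyslop \cite{Hys24} isolated the condition and proved two principal theorems about when it holds, one negative and one positive. Our purpose is to simplify the proofs of both.

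In \S 2 we prove the negative one, \cite[Theorems 1.7 and 2.5]{Hys24}, which was the starting point for \cite{BHR26}.

\begin{theorem}\label{th:A}
Let $\mc{C}$ be a local 2-ring, and let $\CPoi$ be the free 2-ring over $\mc{C}$ on a pointed object $f:\unit\to x$. Then $\CPoi$ is local, and the exact-nilpotence condition fails for the fiber sequence of $f$. If $\mc{C}$ has no nonzero $\otimes$-nilpotent object, then neither does $\CPoi$.
\end{theorem}

The original proof studies a second free category through induced representations, compares the two by a symmetric monoidal restriction functor, and reaches $g$ through an equivalence of opposite categories. We stay inside $\CPoi$. An object $z$ as in Definition~\ref{def:enc} would be infinitely divisible by $x$ or by $y$, in the sense of thick ideals, and counting degrees shows that such an object is zero.

In \S 3 we prove the positive one, under weaker hypotheses.

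\begin{theorem}\label{th:B}
Let $R$ be a connective $\bb{E}_\infty$-ring with $\pi_0(R)$ local. Then $\mo{Perf}(R)$ is a local tt-category satisfying the exact-nilpotence condition.
\end{theorem}

Hyslop proved this when $\pi_*(R)$ is Noetherian and when $R$ is rational \cite[Proposition 3.1, Theorems 3.13 and 3.15(g)]{Hys24}. The rational case is the longest argument of that paper. It reduces to finitely presented rings, builds residue fields using Hironaka's resolution of singularities and Mathew's nilpotence theorem \cite{Mat17}, and then proves a uniqueness statement at the closed point. A second proof is contained in \cite{Hys26}, the closest earlier work to ours. It treats all Schur-finite rational tt-categories by producing tt-fields, and rests on the theory of Nullstellensatzian algebras in \cite{BHR26}. Our proof uses no nilpotence theorem, and no residue field except that of $\pi_0(R)$. We take $z$ to be an explicit summand of $x^{\otimes n}$ and check that $z\otimes g^{\otimes n}=0$ by a diagram chase.

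The last section is not needed for either theorem. It shows that the method of \S 3 does not depend on connectivity.

\begin{theorem}\label{th:C}
A local tt-category which is generated by its unit as a thick subcategory satisfies the exact-nilpotence condition. Consequently, the nerves of steel conjecture holds for $\mo{Perf}(R)$ for every $\bb{E}_\infty$-ring $R$.
\end{theorem}

The rational case is in \cite{Hys26}, and \cite[\S 1]{BHR26} announces work in progress on the finite height case by Burklund and, separately, by Chedalavada. We do not know of an earlier proof in general.

We do not revisit \cite[Theorem 4.3]{Hys24}, which says that the general conjecture is equivalent to a version with $n$ uniformly bounded. Its proof by ultraproducts already takes one paragraph, and the statements it compares are now known to be false.

\subsection{Conventions}
Equalities of maps, and the groups $\mo{Hom}$, are taken in the homotopy category. We write $u$ for $\mo{id}_u$ in tensor products of maps, and $\ideal{u}$ for the thick $\otimes$-ideal generated by $u$.

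For a prime $p$, a 2-ring is \textit{$p$-local} if every other prime acts invertibly on $\unit$. In that case $\Zp[\Sigma_n]$ acts on $u^{\otimes n}$ in the homotopy category, naturally in $u$. For an idempotent $e\in\Zp[\Sigma_n]$, we write $e(u)$ for the summand of $u^{\otimes n}$ that it cuts out. We use the same notation for graded modules, with the Koszul sign rule. Additive symmetric monoidal functors commute with $e(-)$.

\subsection{Acknowledgments}
The idempotents of Lemma~\ref{lem:smith} and their vanishing criterion are due to Jeff Smith, and enter the proof of the periodicity theorem; see \cite[Appendix C]{Rav92} and \cite{HS98}. Over $\bb{Q}$ the criterion is the hook theorem of Berele and Regev \cite{BR87}. Schur functors were brought to the present problem in \cite{Hys26}, following Deligne \cite{Del02}, and Lemma~\ref{lem:finite} is the $p$-local version of an argument in \cite{Maz04} and \cite[\S 3]{Hys26}. Lemma~\ref{lem:day} is a pointwise form of the monoidality of restriction proved in \cite{Hys24}, and Lemma~\ref{lem:krull} iterates a standard observation, for which compare \cite{Bal18}. We include proofs of all these lemmas.

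\section{Failure Without Rigidity}

\subsection{The free category}
Let $\FI$ be the category of finite sets and injections. With disjoint union, it is the free symmetric monoidal $\infty$-category on a pointed object \cite[\S 2.2.4]{HA}. By the universal property of Day convolution \cite[\S 4.8.1]{HA}, the category in Theorem~\ref{th:A} is
\[
\CPoi=\mo{Fun}(\FI^{op},\mo{Ind}(\mc{C}))^{\omega},
\]
which is also its definition in \cite{Hys24}.

For $c\in\mc{C}$ and a finite set $U$, let $c_U$ be the presheaf $S\mapsto\bigoplus_{S\hookrightarrow U}c$. As in any such presheaf category, these objects generate $\CPoi$ as a thick subcategory, and
\begin{equation}\label{eq:yoneda}
\mo{Hom}(c_U,P)\cong\mo{Hom}(c,P(U)),\qquad c_U\otimes c'_V\simeq (c\otimes c')_{U\sqcup V}.
\end{equation}
The generators take values in $\mc{C}$ and vanish on all sufficiently large sets, so the same is true of every object of $\CPoi$. The universal map $f:\unit\to x$ is $\unit_{\emptyset}\to\unit_{\{1\}}$. It is an equivalence at the empty set, so its fiber satisfies $y(\emptyset)\simeq 0$.

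\begin{lemma}\label{lem:day}
For $P,Q\in\CPoi$ we have $(P\otimes Q)(S)\simeq\bigoplus_{A\subseteq S}P(A)\otimes Q(S\smallsetminus A)$.
\end{lemma}
\begin{proof}
The left side is the colimit of $P(U)\otimes Q(V)$ over the opposite of the category of triples $(U,V,i:S\hookrightarrow U\sqcup V)$. Morphisms of triples preserve the subset $A=i^{-1}(U)$, and $(A,S\smallsetminus A,\mo{id})$ is initial among the triples with a given $A$.
\end{proof}

\subsection{A Krull intersection argument}

\begin{lemma}\label{lem:krull}
In any 2-ring, let $\varphi$ be a map with source or target $\unit$, and let $t$ be its cofiber. If $z\otimes\varphi^{\otimes n}=0$, then $z\in\ideal{t^{\otimes m}}$ for all $m\geq 1$.
\end{lemma}
\begin{proof}
The map $\varphi^{\otimes n}$ is a composite of maps of the form $u\otimes\varphi$, so the cofiber of $z\otimes\varphi^{\otimes n}$ lies in $\ideal{z\otimes t}$. As the cofiber of a zero map with source or target $z$, it has $\Sigma z$ or $z$ as a summand. Thus $z\in\ideal{z\otimes t}$. Tensoring this with powers of $t$ gives $\ideal{z}\subseteq\ideal{z\otimes t}\subseteq\ideal{z\otimes t^{\otimes 2}}\subseteq\cdots$.
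\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:A}]
For $P\in\CPoi$ put $\overline{P}=\bigoplus_{i\geq 0}P(\{1,\ldots,i\})$. This is an object of $\mc{C}$, and it vanishes exactly when $P$ does; in particular, $\CPoi$ is nonzero. Suppose $P\otimes Q\simeq 0$. Lemma~\ref{lem:day} gives $P(A)\otimes Q(B)\simeq 0$ for all $A$ and $B$, so $\overline{P}\otimes\overline{Q}\simeq 0$. As $\mc{C}$ is local, we may assume $\overline{P}{}^{\otimes N}\simeq 0$. By the same lemma, each value of $P^{\otimes N}$ is a sum of summands of $\overline{P}{}^{\otimes N}$, so $P^{\otimes N}\simeq 0$. Hence $\CPoi$ is local. If $\mc{C}$ has no nonzero $\otimes$-nilpotent object, we can take $N=1$, which gives the last assertion of the theorem.

Now let $z\in\CPoi$, and choose $m\geq 1$ with $z(S)\simeq 0$ whenever $|S|\geq m$.

If $z\otimes f^{\otimes n}=0$, then $z\in\ideal{y^{\otimes m}}$ by Lemma~\ref{lem:krull}. Since $y(\emptyset)\simeq 0$, Lemma~\ref{lem:day} shows that every object of this ideal vanishes on sets with fewer than $m$ elements. So $z\simeq 0$.

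If $z\otimes g^{\otimes n}=0$, then $z\in\ideal{x^{\otimes m}}$ by Lemma~\ref{lem:krull}. By \eqref{eq:yoneda}, this ideal is generated as a thick subcategory by the $c_U$ with $|U|\geq m$, and these objects and their shifts have no nonzero map to $z$. So $\mo{Hom}(z,z)=0$, and again $z\simeq 0$.
\end{proof}

\section{Connective Rings}

From now on we write $w=\Sigma y$, and continue \eqref{eq:seq} to the cofiber sequence
\[
\unit\xrightarrow{f}x\xrightarrow{q}w.
\]
The main observation is that any idempotent which kills $w$ but not $x$ produces the object we need.

\begin{lemma}\label{lem:key}
In a $p$-local 2-ring, if $e\in\Zp[\Sigma_n]$ is an idempotent with $e(w)\simeq 0$, then $g^{\otimes n}\otimes e(x)=0$.
\end{lemma}
\begin{proof}
Since $(g\otimes x)\circ(y\otimes f)=f\circ g=0$, the map $g\otimes x$ factors through $y\otimes q$. Taking $n$th tensor powers and reordering the factors, $g^{\otimes n}\otimes x^{\otimes n}$ factors through $y^{\otimes n}\otimes q^{\otimes n}$. Let $j:e(x)\to x^{\otimes n}$ be the inclusion. By naturality, $q^{\otimes n}\circ j$ factors through $e(w)$, so it is zero. Therefore
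\[
j\circ\bigl(g^{\otimes n}\otimes e(x)\bigr)=(g^{\otimes n}\otimes x^{\otimes n})\circ(y^{\otimes n}\otimes j)=0,
\]
and $j$ is split injective.
\end{proof}

We next recall Smith's idempotents. Fix a prime $p$ and put $d=p-1$. For $m\geq 0$, let $\lambda_m$ be the Young diagram with rows of lengths $md,(m-1)d,\ldots,d$. Let $n_m$ be its number of boxes, and identify $\Sigma_{n_m}$ with the group of permutations of the boxes. The Young symmetrizer is
\[
c_m=\sum_{\rho,\gamma}\mo{sgn}(\gamma)\,\rho\gamma,
\]
where $\rho$ runs over the permutations preserving each row, and $\gamma$ over those preserving each column. We use the classical facts that $c_m^2=\eta_mc_m$, where $\eta_m$ is the product of the hook lengths of $\lambda_m$, and that $\bb{Q}[\Sigma_{n_m}]c_m$ is the irreducible representation labeled by $\lambda_m$. These facts and Pieri's rule are in \cite[Lecture 4]{FH91}.

\begin{lemma}[Smith]\label{lem:smith}
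The idempotent $e_m=c_m/\eta_m$ lies in $\Zp[\Sigma_{n_m}]$. Let $V$ be a graded free module over a nonzero commutative $\Zp$-algebra $\Lambda$, with $a$ basis elements of even degree and $b$ of odd degree, and put $\delta(V)=a+b/d$. Then $e_m(V)\neq 0$ if and only if $m\leq\delta(V)$.
\end{lemma}
\begin{proof}
A box with $sd+t$ boxes to its right, where $0\leq t<d$, has $s$ boxes below it. Its hook length is $sp+t+1$, which is prime to $p$. This proves the first claim.

The module $e_m(V)$ is obtained by base change from the case $\Lambda=\Zp$, where it is a summand of a finite free module and hence free. Its vanishing is therefore independent of $\Lambda$, and we take $\Lambda=\bb{Q}$. Sort the basis tensors of $V^{\otimes n_m}$ by how often each basis element of $V$ occurs. This writes $V^{\otimes n_m}$ as the sum, over $i_1+\cdots+i_{a+b}=n_m$, of the representations induced from the character of $\Sigma_{i_1}\times\cdots\times\Sigma_{i_{a+b}}$ which is trivial on the first $a$ factors and the sign on the others.

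By Pieri's rule, $\lambda_m$ occurs in this sum if and only if it can be built from the empty diagram by $a$ steps adding at most one box to each column, followed by $b$ steps adding at most one box to each row. This forces row $a+1$ to have at most $b$ boxes. Conversely, if that holds, we can add the first $a$ rows one at a time, and then what remains of the first $b$ columns one at a time. So $e_m(V)\neq 0$ if and only if $(m-a)d\leq b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:B}]
Let $k$ be the residue field of $\pi_0(R)$. Let $p$ be its characteristic if that is positive, and any prime otherwise. Then $\mo{Perf}(R)$ is $p$-local. Consider the symmetric monoidal homological functor $H(u)=\pi_*(k\otimes_Ru)$ from $\mo{Perf}(R)$ to finite-dimensional graded $k$-vector spaces. A nonzero perfect module $u$ has a lowest nonzero homotopy group $\pi_i(u)$, this group is finitely generated over $\pi_0(R)$, and $H_i(u)=k\otimes_{\pi_0(R)}\pi_i(u)$ \cite[Corollaries 7.2.4.5 and 7.2.1.23]{HA}. By Nakayama's lemma, $H(u)=0$ only if $u\simeq 0$. In particular, $\mo{Perf}(R)$ is local.

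Take a fiber sequence \eqref{eq:seq}. As $H(\unit)=k$ is one-dimensional, one of $H(f)$ and $H(g)$ is zero. Dualizing exchanges the roles of $f$ and $g$, both here and in Definition~\ref{def:enc}, so we may assume $H(g)=0$. Then $H(x)\cong k\oplus H(w)$, so $\delta(H(x))=\delta(H(w))+1$. Let $m\geq 1$ be the integer with
\[
\delta(H(w))<m\leq\delta(H(x)).
\]
Since $H$ commutes with $e_m(-)$ and detects zero objects, Lemma~\ref{lem:smith} gives $e_m(w)\simeq 0$ and $e_m(x)\not\simeq 0$. By Lemma~\ref{lem:key}, the object $z=e_m(x)$ satisfies $z\otimes g^{\otimes n_m}=0$.
\end{proof}

\begin{remark}
For rational $R$ every Young symmetrizer can be normalized, so the hook lengths play no role. If $H(g)=0$ and $H(w)$ has even dimension $a$ and odd dimension $b$, one may use the rectangle with $a+1$ rows and $b+1$ columns. This gives the exponent $n=(a+1)(b+1)$.
\end{remark}

\section{Strengthening Theorem~\ref{th:B}}

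Without the functor $H$, we can no longer arrange that $e_m(x)\not\simeq 0$. However, if $e_m(x)$ vanishes, then $f$ is nilpotent on a summand of a power of $w$.

\begin{lemma}\label{lem:other}
In a $p$-local 2-ring, if $m\geq 1$ and $e_m(x)\simeq 0$, then $e_{m-1}(w)\otimes f^{\otimes n_m}=0$.
\end{lemma}
\begin{proof}
Put $n=n_{m-1}$ and $r=n_m-n$. The subdiagram $\mu=\lambda_{m-1}$ of $\lambda_m$ is obtained by deleting the last $d$ boxes of each row, or equivalently the lowest box of each column. Order the boxes so that those of $\mu$ come first. For $\sigma\in\Sigma_{n_m}$, consider
\[
\Phi(\sigma)=(q^{\otimes n}\otimes x^{\otimes r})\circ\sigma\circ(x^{\otimes n}\otimes f^{\otimes r}):x^{\otimes n}\to w^{\otimes n}\otimes x^{\otimes r},
\]
and extend $\Phi$ linearly. If $\sigma(\mu)\neq\mu$, then $q\circ f$ appears as a tensor factor, and $\Phi(\sigma)=0$. Otherwise $\Phi(\sigma)=(\sigma|_\mu\circ q^{\otimes n})\otimes f^{\otimes r}$, because $f^{\otimes r}$ is invariant under permutations.

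Suppose a term $\rho\gamma$ of $c_m$ preserves $\mu$. The sum of the row numbers of a set of boxes is unchanged by $\rho$, and it is strictly larger for $\gamma(\mu)$ than for $\mu$ unless $\gamma(\mu)=\mu$. So $\gamma$ preserves $\mu$, and then so does $\rho$. Each column permutation of $\mu$ extends to exactly one such $\gamma$, with the same sign, and each row permutation of $\mu$ extends to $(d!)^m$ such $\rho$. Hence
\[
\Phi(c_m)=(d!)^m\,(c_{m-1}\circ q^{\otimes n})\otimes f^{\otimes r}.
\]
The left side vanishes by hypothesis, and $d!$ is prime to $p$. So the map $h=e_{m-1}\otimes f^{\otimes r}:w^{\otimes n}\to w^{\otimes n}\otimes x^{\otimes r}$ satisfies $h\circ q^{\otimes n}=0$.

We finish as in Lemma~\ref{lem:key}. Let $\partial:w\to\Sigma\unit$ be the boundary map. The composite $(\partial\otimes x)\circ(w\otimes f)=\Sigma f\circ\partial$ is zero, so $w\otimes f$ lifts along $q\otimes x$. Thus $w^{\otimes n}\otimes f^{\otimes n}$ lifts along $q^{\otimes n}\otimes x^{\otimes n}$. Composing with $h\otimes x^{\otimes n}$ gives $h\otimes f^{\otimes n}=0$, which is the claim.
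\end{proof}

\begin{lemma}\label{lem:finite}
In a $p$-local 2-ring $\mc{T}$, if $u$ lies in the thick subcategory generated by $\unit$, then $e_m(u)\simeq 0$ for some $m$.
\end{lemma}
\begin{proof}
The conclusion passes to retracts, so we may assume that $u$ has a finite filtration $u_\bullet$ whose graded pieces are shifts of $\unit$. Regard $u_\bullet$ as an object of $\mo{Fun}((\bb{Z},\leq),\mo{Ind}(\mc{T}))$ which vanishes in negative degrees. For Day convolution, both the colimit and the total associated graded $\mo{gr}$ are exact symmetric monoidal functors to $\mo{Ind}(\mc{T})$ \cite[\S 3]{Lur15}.

The object $\mo{gr}(u_\bullet)$ is a finite sum of shifts of $\unit$. Permutations act on its tensor powers by the same signed permutation matrices as for the graded free $\Zp$-module with generators in the corresponding degrees. For large $m$, Lemma~\ref{lem:smith} therefore gives $\mo{gr}(e_m(u_\bullet))\simeq e_m(\mo{gr}(u_\bullet))\simeq 0$. Since $e_m(u_\bullet)$ also vanishes in negative degrees, it is zero, and so is its colimit $e_m(u)$.
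\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:C}]
Let $\mc{T}$ be a local tt-category generated by its unit. For distinct primes $p$ and $\ell$, the object $\mo{cofib}(p)\otimes\mo{cofib}(\ell)$ is killed by both $p^2$ and $\ell^2$, so it is zero. By locality, at most one prime fails to act invertibly on $\unit$. Thus $\mc{T}$ is $p$-local for some $p$.

Given a fiber sequence \eqref{eq:seq}, use Lemma~\ref{lem:finite} to choose the least $m$ with $e_m(w)\simeq 0$. Since $e_0(w)=\unit$, we have $m\geq 1$ and $e_{m-1}(w)\not\simeq 0$. If $e_m(x)\not\simeq 0$, take $z=e_m(x)$ and apply Lemma~\ref{lem:key}. Otherwise, take $z=e_{m-1}(w)$ and apply Lemma~\ref{lem:other}.

Finally, the (idempotent completed) localization of $\mo{Perf}(R)$ at any prime is local and generated by its unit. The second assertion now follows from the criterion recalled after Definition~\ref{def:enc}.
\end{proof}

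\end{document}
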